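\documentclass[12pt]{amsart}

\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Chat{\widehat{\mathbb C}}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Analytic capacity is strongly subadditive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that analytic capacity satisfies
$\gamma(E\cup F)+\gamma(E\cap F)\le\gamma(E)+\gamma(F)$ for all compact plane
sets. This settles the subadditivity problem and shows that $\gamma$ extends
to a Choquet capacity. The proof uses a family of kernels on the Schottky
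double which is closed under compression at a point. The disk and the annulus
serve as examples.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The \emph{analytic capacity} of a compact set $E\subset\C$ is
\[
 \gamma(E)=\sup|\varphi'(\infty)|,\qquad
 \varphi'(\infty)=\lim_{\zeta\to\infty}\zeta\varphi(\zeta),
\]
the supremum being over holomorphic $\varphi$ on $\Chat\setminus E$ with
$|\varphi|\le1$ and $\varphi(\infty)=0$. It is the value of a Pick problem with
a double node at infinity. Its study goes back to Ahlfors \cite{Ah} and
Garabedian \cite{Ga}, and Vitushkin \cite{Vi} made it the basic tool of
rational approximation. For general facts we refer to \cite{Tbook}.

Vitushkin asked whether
\begin{equation}\label{eq:semi}
 \gamma(E\cup F)\le C\bigl(\gamma(E)+\gamma(F)\bigr)
\end{equation}
with an absolute constant $C$, and Tolsa \cite{To} proved that this is so. The
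\emph{subadditivity problem} asks whether one can take $C=1$. This is known for
subsets of a line, where $\gamma$ is one quarter of length \cite{Po}, and for
two disjoint continua, by a theorem of Suita \cite{Su}. Davie \cite{Da} studied
the problem in connection with approximation. Younsi and Ransford \cite{YR},
using the discrete approach of Melnikov \cite{Me}, reduced it to finite unions
of disjoint disks of equal radius and gave numerical evidence for a positive
answer. For arbitrary compact sets we know of no result better than Tolsa's.

On a multiply connected domain, Pick problems are governed by a family of
kernels rather than by a single one \cite{Ab,BC}. Jury, Knese and McCullough
\cite{JKM} carried this principle over to distinguished varieties. Their
kernels come in pairs, one on each half of a curve with a reflection symmetry,
and their interpolation theorem rests on the fact that compressing a kernel of
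the family at a point gives, up to conjugation by a function, another member of
the family.

Here we show that \eqref{eq:semi} holds with $C=1$, and
in fact that $\gamma$ is strongly subadditive. The rate at which $\gamma(E)$
grows with $E$ is measured by a compression of the Szeg\H{o} kernel on the
double of $\Chat\setminus E$. This compression lies in a family of kernels with a similar closure property.
Its parameter is such that its value is a sum of positive Gaussian weights over
a lattice, and these sums can be compared for different sets $E$.

\subsection{Garabedian Pairs}
A \emph{disk set} is a union $E$ of finitely many, and at least one, pairwise
disjoint closed disks of positive radius. We write $\Omega=\Chat\setminus E$.
The circles of $\partial E$ are oriented counterclockwise, and $\partial\Omega$
denotes the same circles oriented as the boundary of $\Omega$. If $\psi$ is
holomorphic near $\overline\Omega$ and $\psi(\infty)=1$, then integrating
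$\varphi\psi$ over slightly larger circles and passing to the limit gives
\begin{equation}\label{eq:dual}
 \gamma(E)\le\frac1{2\pi}\int_{\partial E}|\psi|\,|d\zeta|.
\end{equation}

\begin{definition}\label{def:pair}
A \emph{Garabedian pair} for a disk set $E$ is a pair $(f,\psi)$ of functions
holomorphic near $\overline\Omega$ such that
\begin{itemize}
\item[(i)] $f(\infty)=0$, and $|f|=1$ on $\partial E$;
\item[(ii)] $\psi(\infty)=1$, and $\psi$ has no zeros on $\overline\Omega$; and
\item[(iii)] $\frac1i f\psi\,d\zeta=|\psi|\,|d\zeta|$ along $\partial E$.
\end{itemize}
The \emph{defect} of $E$ is the function
\[
 m_E=|\psi|\,(1-|f|^2).
\]
\end{definition}

Such a pair exists \cite{Ga}, and we construct it in
Section~\ref{sec:kernels}. By (iii),
\begin{equation}\label{eq:equality}
 \gamma(E)=f'(\infty)=\frac1{2\pi}\int_{\partial E}|\psi|\,|d\zeta|,
\end{equation}
so $f$ is the Ahlfors function. The pair is unique. Indeed, if $(f_1,\psi_1)$
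is another, then $\frac1{2\pi i}\int_{\partial E}f_1\psi\,d\zeta=\gamma(E)$
forces $f_1=f$. The holomorphic function $\psi_1/\psi$ is then positive on
$\partial E$, and hence equals $1$.

\subsection{Main Results}
\label{subsec:main}

\begin{theorem}\label{thm:main}
For all compact sets $E,F\subset\C$,
\[
 \gamma(E\cup F)+\gamma(E\cap F)\le\gamma(E)+\gamma(F).
\]
\end{theorem}

Equality holds whenever $E$ and $F$ lie on a common line. The theorem follows
by approximation from three results about disk sets, which we state next.

\subsubsection{The defect as a lattice sum}
On real Lipschitz functions on $\Chat$, taken modulo constants, we use the
inner product
\[
 \langle u,u'\rangle=\frac1{2\pi}\int_\C\nabla u\cdot\nabla u'\,dA.
\]
If $E$ is a disk set and $u$ is smooth on $E$, let $P_Eu$ be the continuous
function on $\Chat$ which equals $u$ on $E$ and is harmonic on $\Omega$.

\begin{definition}\label{def:lattice}
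The lattice $\Lambda_E$ consists of the functions $P_Eu$, where $u$ is constant
on each disk of $E$, with values in $\pi\Z$. For $z\in\C\setminus E$, put
\[
 h_{E,z}=-P_E\bigl(\arg(\,\cdot-z)\bigr),
\]
using any continuous branch of the argument on each disk. For a discrete set
$A$ of vectors, put $\rho(A)=\sum_{y\in A}e^{-\|y\|^2}$.
\end{definition}

The rank of $\Lambda_E$ is one less than the number of disks. The coset
$h_{E,z}+\Lambda_E$ does not depend on the branches.

\begin{theorem}\label{thm:formula}
If $E$ is a disk set and $z\in\C\setminus E$, then
\[
 m_E(z)=\frac{\rho(h_{E,z}+\Lambda_E)}{\rho(\Lambda_E)}.
\]
\end{theorem}

Theorem~\ref{thm:formula} is proved in Section~\ref{sec:kernels}. The theta
function identities behind it are due to Fay \cite{Fay}; see also \cite{He}.
Their reading as Gaussian sums over harmonic functions is familiar in physics
as bosonization \cite{ABMNV}.

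\subsubsection{Adding disks}
Say that $E$ is a \emph{subcollection} of a disk set $E'$ if it is the union of
some of the disks of $E'$.

\begin{theorem}\label{thm:monotone}
If $E$ is a nonempty subcollection of a disk set $E'$, then $m_{E'}\le m_E$ on
$\C\setminus E'$.
\end{theorem}

\begin{theorem}\label{thm:increments}
Let $E$ be a subcollection, possibly empty, of a disk set $E'$, and let
$\Delta$ be a closed disk disjoint from $E'$. Then
\[
 \gamma(E'\cup\Delta)-\gamma(E')\le\gamma(E\cup\Delta)-\gamma(E).
\]
\end{theorem}

These are proved in Sections~\ref{sec:lattice} and \ref{sec:growth}.

\subsubsection{Arbitrary sets}
As usual, for $A\subset\C$ let $\gamma(A)$ be the supremum of $\gamma(K)$ over
compact $K\subset A$. Let $\gamma^*(A)$ be the infimum of $\gamma(U)$ over open
$U\supset A$. Tolsa's work shows that $\gamma$ is countably subadditive on Borel
sets up to a constant factor. Theorem~\ref{thm:main} gives exact statements.

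\begin{corollary}\label{cor:choquet}
The set function $\gamma^*$ is countably subadditive and is continuous along
increasing sequences of sets. Every Suslin set $A$, and in particular every
Borel set, satisfies $\gamma^*(A)=\gamma(A)$. Consequently, for Borel sets
$A_n$,
\[
 \gamma\Bigl(\bigcup_n A_n\Bigr)\le\sum_n\gamma(A_n),
\]
and $\gamma(\bigcup_nA_n)=\lim_n\gamma(A_n)$ if the $A_n$ increase.
\end{corollary}

We also obtain Painlev\'e's estimate by length with the best constant. Here
$\cH^1$ is one dimensional Hausdorff measure.

\begin{corollary}\label{cor:length}
Every Borel set $A\subset\C$ satisfies $\gamma(A)\le\frac14\cH^1(A)$.
\end{corollary}

\subsection{Reader's Guide}
Section~\ref{sec:examples} illustrates Theorem~\ref{thm:formula} and is not
used later. Section~\ref{sec:kernels} introduces the family of kernels and
computes the defect. Section~\ref{sec:lattice} compares lattice sums, and
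Section~\ref{sec:growth} integrates the resulting inequality along a growing
disk. Theorem~\ref{thm:main} is proved in Section~\ref{sec:approx} and the
corollaries in Section~\ref{sec:borel}.

\section{Examples}
\label{sec:examples}

\subsection{The disk}
For $E=\{|\zeta|\le r\}$ the Garabedian pair is $f=r/\zeta$, $\psi=1$, so that
$m_E(z)=1-r^2/|z|^2$. On the other side, $\Lambda_E=\{0\}$, and up to a constant
\[
 h_{E,z}(\zeta)=\im\sum_{k\ge1}\frac{\zeta^k}{kz^k},\qquad \zeta\in E.
\]
The Dirichlet integral of this function over $E$ is
$\pi\sum_k k^{-1}(r/|z|)^{2k}$. By reflection, the integral over $\Omega$ is the
same. Thus $\|h_{E,z}\|^2=-\log(1-r^2/|z|^2)$, in agreement with
Theorem~\ref{thm:formula}.

\subsection{The annulus}
If $E$ consists of two disks, then $\Omega$ is conformally an annulus
$\{q<|\zeta|<1\}$, and $\Lambda_E=\Z\lambda$ with
$\|\lambda\|^2=\pi^2/\log(1/q)$. Write $h_{E,z}=s\lambda+h^\perp$ with
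$h^\perp\perp\lambda$. Theorem~\ref{thm:formula} and Poisson summation give
\[
 m_E(z)=e^{-\|h^\perp\|^2}\,
 \frac{\sum_{k\in\Z}q^{k^2}\cos2\pi ks}{\sum_{k\in\Z}q^{k^2}}.
\]
The quotient is $1-4q\sin^2\pi s+O(q^2)$. For small disks with radii $r_1,r_2$
and centers at distance $d$, the number $q$ is approximately $r_1r_2/d^2$, and
$\pi s$ is approximately the angle which the centers subtend at $z$. So
$4q\sin^2\pi s$ is approximately $r_1r_2$ times the squared Menger curvature of
$z$ and the two centers. This is the term found by Melnikov \cite{Me}.

\section{Kernels on the double}
\label{sec:kernels}

Fix a disk set $E$ with boundary circles $\Gamma_0,\dots,\Gamma_g$. Let
$X=\overline\Omega\cup\Omega^*$ be the Schottky double of $\Omega$. It is a
compact Riemann surface of genus $g$, with an antiholomorphic involution
$x\mapsto x^*$ whose fixed set is $\partial\Omega$. For a meromorphic
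differential $\eta$, let $\eta^\sharp$ be the complex conjugate of its pullback
under the involution. If $\eta^\sharp=\eta$, then $\eta$ is real along
$\partial\Omega$. For harmonic $u$, we write $*du$ for the differential of a
local harmonic conjugate of $u$.

Choose disjoint smooth arcs $\alpha_1,\dots,\alpha_g$, with interiors in
$\Omega\setminus\{\infty\}$, such that $\alpha_j$ runs from $\Gamma_0$ to
$\Gamma_j$. They can be chosen to avoid any given point of $\Omega$. The cycles
$A_j=\alpha_j-\alpha_j^*$ and $B_j=\Gamma_j$, $1\le j\le g$, with $\Gamma_j$
oriented as in $\partial\Omega$, form a canonical homology basis.

Let $\omega_j$ be the harmonic measure of $\Gamma_j$, extended to $E$ so as to
be locally constant there. Then $\omega=(\omega_1,\dots,\omega_g)$ satisfies
$\Lambda_E=\{\pi k\cdot\omega:k\in\Z^g\}$. The differentials
$v_j=\frac12(d\omega_j+i*d\omega_j)$ extend holomorphically to $X$, with
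$v_j^\sharp=-v_j$ and
\[
 \int_{A_k}v_j=\delta_{jk},\qquad
 \int_{B_k}v_j=\pi i\,\langle\omega_j,\omega_k\rangle.
\]
Hence the Riemann theta function for this basis is
\begin{equation}\label{eq:theta}
 \theta(e)=\sum_{k\in\Z^g}
 \exp\bigl(-\|\pi k\cdot\omega\|^2+2\pi i\,k\cdot e\bigr),\qquad e\in\C^g.
\end{equation}
It is even and satisfies $\theta(\bar e)=\overline{\theta(e)}$. It is positive
on $i\R^g$, term by term, and on $\R^g$, by Poisson summation. When $g=0$ we
have $\theta=1$.

The domain $\Omega_0=\Omega\setminus\bigcup\alpha_j$ is simply connected. Let
$I$ be a small open arc of $\Gamma_0$ away from the $\alpha_j$, and put
$X_0=\Omega_0\cup I\cup\Omega_0^*$. This is a simply connected domain which
misses all the $A_j$ and $B_j$. The Riemann mapping theorem and reflection give
a holomorphic coordinate $t$ on $X_0$ with $t(x^*)=\overline{t(x)}$. Integrals
of $v=(v_1,\dots,v_g)$ are taken along paths in $X_0$. Thus
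\begin{equation}\label{eq:abel}
 \int_{y^*}^{x^*}v=-\overline{\int_y^xv},\qquad
 \int_{w^*}^{w}v=\omega(w)\quad(w\in\Omega_0).
\end{equation}

\subsection{Compression}
Let $\Pi(x,y)$ be the prime form of $X$, written as a function on
$X_0\times X_0$ by means of the coordinate $t$. For $\theta(e)\ne0$, put
\[
 S_e(x,y)=\frac{\theta\bigl(e+\int_y^xv\bigr)}{\theta(e)\,\Pi(x,y)},
 \qquad S=S_0.
\]
This is our family of kernels. We use the following four facts, which hold on
every compact Riemann surface with $\theta(0)\neq0$. They are in
\cite[Chapter II]{Fay}, where the prime form has the opposite sign.

\begin{itemize}
\item[(F1)] $\Pi$ is holomorphic and antisymmetric, and vanishes only on the
diagonal. Moreover $\Pi(x,y)/(t(x)-t(y))\to1$ as $x\to y$.
\item[(F2)] For distinct $a,b\in X_0$, the differential
$d_x\log(\Pi(x,a)/\Pi(x,b))$ extends to the unique meromorphic differential
$\eta_{a,b}$ on $X$ which has zero $A$-periods and whose only poles are simple
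ones at $a$ and $b$, with residues $1$ and $-1$.
\item[(F3)] There is a square root $\cL$ of the canonical bundle such that
$S(x,y)\sqrt{dt(x)}\sqrt{dt(y)}$ extends to a meromorphic section of
$\cL\boxtimes\cL$ on $X\times X$. It has a simple pole with residue $1$ along
the diagonal and no other poles.
\item[(F4)] (The trisecant identity.) For distinct $x,y,a,b\in X_0$,
\begin{multline*}
 S_e(x,a)S_e(y,b)-S_e(x,b)S_e(y,a)\\
 =\frac{\theta\bigl(e+\int_a^xv+\int_b^yv\bigr)}{\theta(e)}\cdot
 \frac{\Pi(x,y)\,\Pi(b,a)}{\Pi(x,a)\,\Pi(x,b)\,\Pi(y,a)\,\Pi(y,b)}.
\end{multline*}
\end{itemize}

When $S_e(y,b)\ne0$, identity (F4) can be written
\[
 S_e(x,a)-\frac{S_e(x,b)S_e(y,a)}{S_e(y,b)}
 =\frac{\Pi(x,y)}{\Pi(x,b)}\;S_{e'}(x,a)\;\frac{\Pi(b,a)}{\Pi(y,a)},
\]
where $e'=e+\int_b^yv$. This is the counterpart here of the compression
stability in \cite{JKM}. We will compress at points of $\Omega^*$ and evaluate
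at their reflections in $\Omega$.

\begin{lemma}\label{lem:real}
For distinct $x,y\in X_0$, we have $\Pi(x^*,y^*)=\overline{\Pi(x,y)}$ and
$S(x^*,y^*)=\overline{S(x,y)}$.
\end{lemma}

\begin{proof}
The involution takes $A_j$ to $-A_j$, so uniqueness in (F2) gives
\begin{equation}\label{eq:etasharp}
 \eta_{a^*,b^*}^\sharp=\eta_{a,b}.
\end{equation}
Put $r(x,y)=\overline{\Pi(x^*,y^*)}/\Pi(x,y)$. By (F1), $r$ is holomorphic,
symmetric, free of zeros, and equal to $1$ on the diagonal. By
\eqref{eq:etasharp}, $r(x,a)/r(x,b)$ is independent of $x$. Comparing $x=a$ with
$x=b$ gives $r(a,b)^2=1$, and so $r=1$ by connectedness. The statement about $S$
follows from \eqref{eq:abel} and the symmetries of $\theta$.
\end{proof}

\begin{lemma}\label{lem:compress}
For distinct $z,w\in\Omega_0$, put $\xi=i\int_w^z*d\omega$, the path lying in
$\Omega_0$. Then
\[
 |S(z,w)|^2-|S(z,w^*)|^2=\frac{\theta(\xi)}{\theta(0)}\cdot
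 \frac{|\Pi(z,z^*)\,\Pi(w,w^*)|}{|\Pi(z,w)\,\Pi(z,w^*)|^2}>0.
\]
\end{lemma}

\begin{proof}
Apply (F4) with $e=0$ and $(x,y,a,b)=(z,z^*,w,w^*)$, and use
Lemma~\ref{lem:real}. By \eqref{eq:abel}, the argument of $\theta$ is
$2i\im\int_w^zv=\xi$. This lies in $i\R^g$, so $\theta(\xi)>0$. The function
$\Pi(z,z^*)$ is purely imaginary and has no zeros on the connected set
$\Omega_0$. Hence
$\Pi(z,z^*)\Pi(w^*,w)=\Pi(z,z^*)\overline{\Pi(w,w^*)}$ is positive.
\end{proof}

\subsection{Existence of the pair}
By (F3), for $a,b\in X_0$ the differential
$\Phi_{a,b}=S(\cdot,a)S(\cdot,b)\,dt$ extends meromorphically to $X$ and is
holomorphic off $\{a,b\}$. For $w\in\Omega_0$, the number $S(w,w^*)$ is purely
imaginary, and it is nonzero because $\theta(\omega(w))>0$. So we may define
\[
 f_w=\frac{\Phi_{w,w^*}}{\Phi_{w,w}}=\frac{S(\cdot,w^*)}{S(\cdot,w)},\qquad
 \nu_w=\frac{\Phi_{w,w^*}}{2\pi i\,S(w,w^*)}.
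\]

\begin{lemma}\label{lem:pair}
Let $w\in\Omega_0$.
\begin{itemize}
\item[(i)] The function $f_w$ is holomorphic near $\overline\Omega$, has a
simple zero at $w$, and has modulus $1$ on $\partial\Omega$.
\item[(ii)] The differential $\Phi_{w,w}$ has no zeros on $\overline\Omega$.
\item[(iii)] The differential $\nu_w$ is positive along $\partial\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $f_w$ is meromorphic on $X$ and has a simple zero at $w$. By
Lemma~\ref{lem:compress}, $|f_w|<1$ on $\Omega_0$, which is dense in
$\overline\Omega$. By Lemma~\ref{lem:real}, $f_w(x^*)=1/\overline{f_w(x)}$. This
proves (i), and shows that all poles of $f_w$ lie in $\Omega^*$.

It follows that $f_w$ is a proper map of $\Omega$ onto the unit disk. It sends
each of the $g+1$ boundary circles onto the unit circle, so its degree is at
least $g+1$. Thus $f_w^2=\Phi_{w^*,w^*}/\Phi_{w,w}$ has at least $2g+2$ poles on
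$X$, counted with multiplicity. The numerator has just one double pole. So does
the denominator, which therefore has exactly $2g$ zeros. Hence every zero of
$\Phi_{w,w}$ is a pole of $f_w$, and (ii) follows.

Since $\Phi_{w,w^*}^\sharp=\Phi_{w,w^*}=f_w\Phi_{w,w}$, the differential $\nu_w$
is real and free of zeros along $\partial\Omega$. Its sign on $\Gamma_j$ is
therefore constant, and by continuity this sign does not depend on
$w\in\Omega_0$. The residue theorem gives $\int_{\partial\Omega}\nu_w=1$.

To find the sign, let $w$ tend within $\Omega_0$ to a point of $\Gamma_j$. The
quotient
\[
 \frac{|S(x,w)S(x,w^*)|}{|S(w,w^*)|}
\]
is unchanged if, in the variables $w$ and $w^*$, we replace $t$ by a local
coordinate at the limit point. In such a coordinate (F3) shows that the
denominator tends to infinity, while the numerator stays bounded for
$x\in\partial\Omega\setminus\Gamma_j$. Hence $\int_{\Gamma_j}\nu_w\to1$, and the
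sign is positive.
\end{proof}

From now on $w=\infty$. Let $\kappa\ne0$ be the limit of
$\zeta\,(t(\zeta)-t(\infty))$ as $\zeta\to\infty$, and define $\psi$ near
$\overline\Omega$ by
\[
 \Phi_{w,w}=-\kappa^{-1}\psi\,d\zeta.
\]
Then $\psi$ is holomorphic, $\psi(\infty)=1$, and $\psi$ has no zeros on
$\overline\Omega$. Let $f$ be the unimodular multiple of $f_w$ with
$f'(\infty)>0$. The differential $\frac1{2\pi i}f\psi\,d\zeta$ is a constant
multiple of $\nu_w$, and its integral over $\partial E$ is $f'(\infty)>0$. So it
is positive along $\partial E$, and $(f,\psi)$ is the Garabedian pair of $E$.
For finite $z\in\Omega_0$,
\begin{equation}\label{eq:mS}
 m_E(z)=|\kappa|\,|t'(z)|\,\bigl(|S(z,w)|^2-|S(z,w^*)|^2\bigr).
\end{equation}

\subsection{Proof of Theorem \ref{thm:formula}}
Fix $z\in\C\setminus E$ and choose the arcs $\alpha_j$ to avoid it. Let
$\ell\subset\Omega_0$ be a smooth simple arc from $z$ to $\infty$ which ends in
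a ray. Let $\beta$ be a branch of $\arg(\zeta-z)$ on $\C\setminus\ell$, and put
$h=-P_E\beta$. This is an admissible choice of $h_{E,z}$.

\begin{lemma}\label{lem:flux}
If $u$ is smooth on $E$ and $u=P_Eu$, then
$\langle h,u\rangle=\int_\infty^z*du$, the integral being along $\ell$.
\end{lemma}

\begin{proof}
In polar coordinates about $z$, the function $\nabla\beta\cdot\nabla u$ is a
radial function times the angular derivative of $u$. It is integrable, and so
$\int_\C\nabla\beta\cdot\nabla u\,dA=0$. Since $\beta+h$ vanishes on $E$ and $u$
is harmonic on $\Omega$, Stokes' theorem gives
\[
 2\pi\langle h,u\rangle=\int_{\Omega\setminus\ell}d(\beta+h)\wedge*du
 =\int_{\partial(\Omega\setminus\ell)}(\beta+h)*du.
\]
The circles $\Gamma_j$ contribute nothing. Neither, in the limit, do small
circles about $z$ and $\infty$. As $\ell$ is traversed from $z$ to $\infty$, the
value of $\beta$ on its right exceeds that on its left by $2\pi$. The boundary
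integral is therefore $-2\pi\int_z^\infty*du$.
\end{proof}

Now consider the function
\[
 p(x)=\frac{\Pi(x,z)\,\Pi(x,z^*)}{\Pi(x,w)\,\Pi(x,w^*)}.
\]
On $\Omega_0$ it has just a simple zero at $z$ and a simple pole at $w=\infty$.
Hence $p(\zeta)=(\zeta-z)e^{H(\zeta)}$ with $H$ holomorphic on $\Omega_0$. By
(F1) and Lemma~\ref{lem:real},
\[
 e^{\re H(z)}=\frac{|t'(z)|\,|\Pi(z,z^*)|}{|\Pi(z,w)\,\Pi(z,w^*)|},\qquad
 e^{\re H(\infty)}=\frac{|\Pi(z,w)\,\Pi(z,w^*)|}{|\kappa|\,|\Pi(w,w^*)|}.
\]
Combining this with \eqref{eq:mS} and Lemma~\ref{lem:compress} gives
\begin{equation}\label{eq:mH}
 m_E(z)=e^{\re H(z)-\re H(\infty)}\,\frac{\theta(\xi)}{\theta(0)},
 \qquad \xi=i\int_\infty^z*d\omega.
\end{equation}

We claim that $\im H$ differs from $h$ by a constant. By (F2), $d\log p$ extends
to $\eta=\eta_{z,w}+\eta_{z^*,w^*}$. By \eqref{eq:etasharp}, $\eta^\sharp=\eta$.
Thus $\im\eta$ vanishes along $\partial\Omega$, and
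\[
 2i\im\int_{\alpha_j}\eta=\int_{A_j}\eta=0.
\]
The differential $dH=\eta-d\zeta/(\zeta-z)$ extends holomorphically to a
neighborhood of $\overline\Omega$. Its imaginary part $\im\eta-d\beta$ has zero
period around each $\Gamma_j$, so $\im H$ extends to a single valued harmonic
function on $\overline\Omega$. The function $\beta+\im H$ has differential
$\im\eta$. It is therefore constant on each $\Gamma_j$. The constants are equal,
because the arcs $\alpha_j$ miss $\ell$ and $\im\int_{\alpha_j}\eta=0$. This
proves the claim.

It follows that $*dh=-d\re H$ on $\Omega_0$. Lemma~\ref{lem:flux}, applied to
$u=h$ and to $u=\pi k\cdot\omega$, now gives
\[
 \|h\|^2=\re H(\infty)-\re H(z),\qquad
 2\pi i\,k\cdot\xi=-2\langle h,\pi k\cdot\omega\rangle.
\]
Substituting these into \eqref{eq:theta} and \eqref{eq:mH}, we obtain
\[
 m_E(z)=\frac{\sum_k\exp\bigl(-\|h+\pi k\cdot\omega\|^2\bigr)}
 {\sum_k\exp\bigl(-\|\pi k\cdot\omega\|^2\bigr)},
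\]
which is the assertion. \qed

\section{Lattice sums}
\label{sec:lattice}

The next lemma belongs to a known class of correlation inequalities. See
Fr\"ohlich and Park \cite{FP} and, for the monotonicity of such ratios on a
general lattice, Regev and Stephens-Davidowitz \cite{RS}. The duplication of
variables in the proof goes back to Ginibre \cite{Gi}.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a discrete subgroup of a finite dimensional real inner product
space, and let $P$ be an orthogonal projection. Suppose that $P\Lambda$ is
discrete and that $\Lambda\cap\ker P=\Z\lambda$ with $\lambda\ne0$. Then, for
every vector $h$,
\[
 \frac{\rho(h+\Lambda)}{\rho(\Lambda)}\le\frac{\rho(Ph+P\Lambda)}{\rho(P\Lambda)}.
\]
\end{lemma}

\begin{proof}
Put $Q=1-P$. For $s>0$, let $q_s(y)=\|Py\|^2+s\|Qy\|^2$ and
$\rho_s(A)=\sum_{y\in A}e^{-q_s(y)}$. We first show that
$R(s)=\rho_s(h+\Lambda)/\rho_s(\Lambda)$ is nonincreasing. Differentiation gives
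\[
 -\rho_s(\Lambda)^2R'(s)=\sum_{y\in h+\Lambda}\ \sum_{y'\in\Lambda}
 \bigl(\|Qy\|^2-\|Qy'\|^2\bigr)e^{-q_s(y)-q_s(y')}.
\]
The substitution $a=y+y'$, $b=y-y'$ is a bijection onto the pairs
$a,b\in h+\Lambda$ with $a-b\in2\Lambda$. Under it,
\[
 \|Qy\|^2-\|Qy'\|^2=\langle Qa,Qb\rangle,\qquad
 q_s(y)+q_s(y')=\tfrac12\bigl(q_s(a)+q_s(b)\bigr).
\]
Letting $C$ run over the cosets of $2\Lambda$ in $h+\Lambda$, we find
\[
 -\rho_s(\Lambda)^2R'(s)
 =\sum_C\Bigl\|\sum_{a\in C}e^{-q_s(a)/2}\,Qa\Bigr\|^2\ge0.
\]

It remains to compute the limit of $R$ at $0$. For any $y$, comparison with an
integral shows that
\[
 \sqrt s\sum_{n\in\Z}e^{-s\|Qy+n\lambda\|^2}
\]
is at most $\sqrt s+\sqrt\pi/\|\lambda\|$, and that it tends to
$\sqrt\pi/\|\lambda\|$ as $s\to0$. Group the terms of $\rho_s(h+\Lambda)$ by the
value of $Py$. Dominated convergence gives
\[
 \sqrt s\,\rho_s(h+\Lambda)\longrightarrow
 \frac{\sqrt\pi}{\|\lambda\|}\,\rho(Ph+P\Lambda),
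\]
and the same holds with $h=0$. So the desired inequality is $R(1)\le R(0+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
By induction we may assume that $E'$ has one more disk than $E$. Fix
$z\in\C\setminus E'$ and put $h=h_{E',z}$. Let $V$ be the finite dimensional
space spanned by $h$, by $\Lambda_{E'}$, and by their images under $P_E$.

The map $P_E$ is idempotent on $V$. For $u,u'\in V$, the function $P_Eu$ is
harmonic off $E$ and $u'-P_Eu'$ vanishes on $E$, so these two functions are
orthogonal by Green's formula. Thus $P_E$ is an orthogonal projection on $V$.

Directly from the definitions, $P_Eh=h_{E,z}$ and $P_E\Lambda_{E'}=\Lambda_E$.
Recalling that we work modulo constants, we see that $\Lambda_{E'}\cap\ker P_E$
is generated by the element of $\Lambda_{E'}$ which equals $0$ on $E$ and $\pi$
on the remaining disk. Now apply Lemma~\ref{lem:lattice} and
Theorem~\ref{thm:formula}.
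\end{proof}

\section{Growing a disk}
\label{sec:growth}

We use without further comment that $\gamma$ is increasing, and that
$\gamma(K_n)\to\gamma(K)$ when compact sets $K_n$ decrease to $K$. The latter
follows from normal families.

Let $E$ be a disk set or the empty set. Let $\Delta$ be a closed disk, with
center $c$ and radius $R$, which is disjoint from $E$. For $0<r\le R$, put
$E_r=E\cup\{|\zeta-c|\le r\}$ and
\[
 J_E(r)=\frac1{4\pi}\int_{|\zeta-c|=r}\partial_nm_{E_r}\,|d\zeta|,
\]
where $\partial_n$ is the radial derivative, directed away from $c$. The next
proposition is a variational formula of Hadamard type; compare \cite{Sc}.

\begin{proposition}\label{prop:hadamard}
If $E$ is a subcollection of a disk set $E'$ disjoint from $\Delta$, then
$J_{E'}\le J_E$. Moreover,
\[
 \gamma(E\cup\Delta)-\gamma(E)=\int_0^RJ_E(r)\,dr.
\]
\end{proposition}

\begin{proof}
The functions $m_{E'_r}$ and $m_{E_r}$ are smooth up to the circle
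$|\zeta-c|=r$ and vanish on it. Outside the circle, $m_{E'_r}\le m_{E_r}$ by
Theorem~\ref{thm:monotone}. Comparing normal derivatives gives the first
statement. In particular, $J_E\le J_\emptyset=1$, the last equality coming from
$m_{\emptyset_r}=1-r^2/|\zeta-c|^2$.

Put $G(r)=\gamma(E_r)$. Fix $r$, and let $(f,\psi)$ be the Garabedian pair of
$E_r$. For $s$ on either side of $r$ and close to it, both functions are
holomorphic near the closure of $\Chat\setminus E_s$. By \eqref{eq:dual} and
\eqref{eq:equality},
\[
 G(s)\le U(s):=\frac1{2\pi}\int_{\partial E_s}|\psi|\,|d\zeta|,
 \qquad G(r)=U(r).
\]
The function $W=(\zeta-c)f\psi$ is positive on the circle $|\zeta-c|=r$, so
$\partial_n|W|=0$ there by the Cauchy--Riemann equations. Since
$|\zeta-c|\,|\psi|=|W|/|f|$, it follows that on this circle
\[
 \partial_n\bigl(|\zeta-c|\,|\psi|\bigr)=-r\,|\psi|\,\partial_n|f|
 =\tfrac r2\,\partial_nm_{E_r}.
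\]
Hence $U'(r)=J_E(r)$, and
\begin{equation}\label{eq:touch}
 G(s)\le G(r)+J_E(r)(s-r)+o(|s-r|)\qquad(s\to r).
\end{equation}

The nondecreasing function $G$ is continuous from the right, by
\eqref{eq:touch}. It is also continuous from the left: for $s<r$ we have
$|f|\le1+O(r-s)$ off $E_s$, so that $G(s)\ge G(r)/(1+O(r-s))$. By
\eqref{eq:touch}, its upper right derivative is everywhere at most
$J_E(r)\le1$. Therefore $G$ is Lipschitz. Since \eqref{eq:touch} holds on both
sides of $r$, we have $G'(r)=J_E(r)$ wherever $G$ is differentiable. Finally,
$G(0+)=\gamma(E\cup\{c\})=\gamma(E)$, because a point is removable.
\end{proof}

Theorem~\ref{thm:increments} follows by applying the proposition to $E$ and to
$E'$.

\section{Approximation by disk sets}
\label{sec:approx}

That the subadditivity problem reduces to disks is known \cite{Me,YR}. The
following lemma makes the reduction in the form needed for strong
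subadditivity.

\begin{lemma}\label{lem:approx}
Let $U\subset\C$ be bounded and open, and let $E_n\subset U$ be disk sets such
that the area of $U\setminus E_n$ tends to $0$. Then
$\gamma(K)\le\liminf_n\gamma(E_n)$ for every compact $K\subset U$.
\end{lemma}

\begin{proof}
Let $(f_n,\psi_n)$ be the Garabedian pair of $E_n$, and let $\mu_n$ be the
measure $\frac1{2\pi i}\psi_n\,d\zeta$ on $\partial E_n$. Its total variation is
$\gamma(E_n)\le\gamma(\overline U)$. Cauchy's formula gives
\[
 \psi_n(z)=1+\int\frac{d\mu_n(\zeta)}{z-\zeta},\qquad z\notin E_n.
\]
By Minkowski's inequality, the norms of $\psi_n$ in $L^{3/2}(U\setminus E_n)$
are bounded. By H\"older's inequality, $\int_{U\setminus E_n}|\psi_n|\,dA\to0$.

Let $\varphi$ be holomorphic on $\Chat\setminus K$, with $|\varphi|\le1$ and
$\varphi(\infty)=0$. Choose a smooth function $0\le\chi\le1$ which vanishes near
$K$ and equals $1$ outside a compact subset of $U$. Stokes' theorem, applied to
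$\chi\varphi\psi_n\,d\zeta$ between $\partial E_n$ and a large circle, gives
\[
 \varphi'(\infty)=\int\chi\varphi\,d\mu_n
 +\frac1\pi\int_{U\setminus E_n}\varphi\,\psi_n\,
 \frac{\partial\chi}{\partial\bar\zeta}\,dA.
\]
Hence $|\varphi'(\infty)|\le\gamma(E_n)+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $A,B,C$ are pairwise disjoint, and that each is a disk set or
is empty. Add the disks of $C$ one at a time, both to $A$ and to $A\cup B$.
Summing the inequalities of Theorem~\ref{thm:increments} gives
\begin{equation}\label{eq:ABC}
 \gamma(A\cup B\cup C)+\gamma(A)\le\gamma(A\cup B)+\gamma(A\cup C).
\end{equation}

Now let $E$ and $F$ be compact, and assume as we may that they are nonempty. Let
$U\supset E$ and $V\supset F$ be finite unions of open disks. The open sets
\[
 U\cap V,\qquad U\setminus\overline V,\qquad V\setminus\overline U
\]
are disjoint, and they cover $U\cup V$ up to a set of zero area. By Vitali's
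covering theorem they contain, respectively, finite unions $A_n,B_n,C_n$ of
disjoint closed disks which omit area at most $1/n$. By \eqref{eq:ABC},
\[
 \gamma(A_n\cup B_n\cup C_n)+\gamma(A_n)
 \le\gamma(\overline U)+\gamma(\overline V).
\]
Apply Lemma~\ref{lem:approx} to $E\cup F\subset U\cup V$ and, if $E\cap F$ is
nonempty, to $E\cap F\subset U\cap V$. This gives
\[
 \gamma(E\cup F)+\gamma(E\cap F)\le\gamma(\overline U)+\gamma(\overline V).
\]
Finally, let $\overline U$ and $\overline V$ shrink to $E$ and $F$.
\end{proof}

\section{Analytic capacity of Borel sets}
\label{sec:borel}

\begin{proof}[Proof of Corollary \ref{cor:choquet}]
We use the following theorem of Choquet \cite{Ch}; see also
\cite[Chapter III]{DM}. Let $c$ be a finite, increasing, strongly subadditive
function on the compact subsets of $\C$, with $c(\emptyset)=0$, which is
continuous along decreasing sequences. Then the associated outer capacity is
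countably subadditive and continuous along increasing sequences of arbitrary
sets, and it agrees with the inner capacity on Suslin sets. By
Theorem~\ref{thm:main}, $\gamma$ satisfies these hypotheses.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:length}]
For a compact rectifiable arc $J$, the analytic capacity equals the logarithmic
capacity, and this is at most $\frac14\cH^1(J)$ \cite[Section 5.3]{Ra}. A Borel
subset $B$ of such an arc can be covered by countably many subarcs of total
length arbitrarily close to $\cH^1(B)$. So $\gamma(B)\le\frac14\cH^1(B)$, by
Corollary~\ref{cor:choquet}.

We may assume that $\cH^1(A)<\infty$. Then $A$ is a disjoint union of Borel sets
$A_0,A_1,\dots$, where $A_0$ is purely unrectifiable and each $A_j$ with
$j\ge1$ lies in a $C^1$ arc \cite[Chapter 15]{Ma}. By David's theorem
\cite{David}, a compact purely unrectifiable set of finite length has zero
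analytic capacity, and so $\gamma(A_0)=0$. A second application of
Corollary~\ref{cor:choquet} gives
\[
 \gamma(A)\le\sum_{j\ge1}\gamma(A_j)\le\tfrac14\cH^1(A).\qedhere
\]
\end{proof}

\end{document}
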